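\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{subsection}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\ocM{\overline{\mathcal{M}}}
\newcommand\oH{\overline{H}}
\newcommand\oM{\overline{M}}
\newcommand\oK{\overline{K}}
\newcommand\oR{\overline{R}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
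\newcommand\rH{\mathrm{H}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Sw{\operatorname{Sw}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\spe{\operatorname{sp}}

\begin{document}

\title{Hurwitz spaces at primes dividing the order of the group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and $G$ a finite group. We compare the moduli space of
tamely ramified $G$-covers of the projective line in characteristic $p$
with its counterpart in characteristic $0$. When $p\nmid |G|$ the
comparison goes back to Grothendieck \cite{SGA1} and Fulton \cite{Fulton}.
When $p$ divides $|G|$, covers can degenerate to inseparable maps, and even
the existence of a cover with given ramification is unknown in general. We
prove that the two spaces have the same components, and the same cohomology
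in a range of degrees, once $p$ is large compared with the \emph{local}
monodromy. The degree of the cover, its genus and the Sylow $p$-subgroup of
$G$ may be arbitrarily large.

We start from the compactification by stable curves with a group action, as
in Bouw--Wewers \cite{BW} and Abramovich--Romagny \cite{AR}. Its special
fiber has extra components coming from inseparable reduction. For $|G|=p$
the limit objects are described in \cite{AR} as torsors under group schemes.
Here we contract these components instead of describing them, using
semiampleness theorems of Keel \cite{Keel} and Witaszek \cite{Witaszek}.
The contraction remembers only a separable cover, whose moduli are bounded
by a conductor.

\subsection{Hurwitz spaces}
Let $k=\overline{\FF}_p$, let $K$ be a finite extension of $W(k)[1/p]$, and
let $R$ be its ring of integers. Fix a compatible system of primitive roots
of unity of order prime to $p$ in $R$, so that tame inertia groups have
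distinguished generators. Let $n\ge2$, and let $C=(C_0,\dots,C_n)$ be
conjugacy classes in $G$ of elements of order prime to $p$. The class $C_0$
is allowed to be trivial.

A \emph{cover of type $C$} is a tame $G$-Galois cover $Y\to X$ of smooth
projective geometrically connected curves, where $X$ has genus $0$ and is
marked by distinct points $b_0,\dots,b_n$. It is required to be \'etale
away from these points and to have inertia class $C_i$ at $b_i$. Covers of
type $C$ have a coarse moduli scheme $H$ over $R$. It is separated, of
finite type and \'etale over $M=M_{0,n+1}$, and $H_K\to M_K$ is finite
\cite[\S4]{RW}. The components of $H_{\oK}$ correspond to the orbits of the
pure braid group on tuples
\begin{equation}\label{nielsen}
(g_0,\dots,g_n),\qquad g_i\in C_i,\qquad g_0\cdots g_n=1,\qquad
\langle g_0,\dots,g_n\rangle=G,
\end{equation}
taken up to conjugation.

Let $\cL$ be a locally constant constructible sheaf of $\ZZ/N\ZZ$-modules
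on $H$, with $p\nmid N$. Since $H$ is smooth over $R$, there is a
specialization map
$$
\spe:\rH^m(H_{\oK},\cL)=\rH^m(H_{\oR},\cL)\longrightarrow \rH^m(H_k,\cL),
$$
where $\oR$ is the integral closure of $R$ in $\oK$.

\subsection{Small ramification}
We measure the local monodromy with a finite-dimensional representation $V$
of $G$ over any field of characteristic different from $p$.

\begin{definition}
For a subgroup $\Gamma\subset G$ put $a(\Gamma)=\dim V-\dim V^\Gamma$, and
put $a_i=a(\langle g_i\rangle)$ for $g_i\in C_i$. Set
$$
\beta=\min_Q\ \frac{a(Q)}{\log_p|Q|},
$$
where $Q$ runs over the nontrivial $p$-subgroups of $G$. If there are none,
set $\beta=\infty$.
\end{definition}

For the permutation representation of a subgroup of $\mathfrak S_d$, the
number $a_i$ is the \emph{index} of $C_i$, namely $d$ minus the number of
cycles, and $\beta\ge p-1$ whatever $d$ is (see \ref{Sec:beta}).

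\begin{theorem}\label{main}
Let $2\le s\le n$. Assume that $a_1,\dots,a_n$ are positive and that any
$s$ of them have sum at most $\beta$. Then for every $\cL$ as above the map
$$
\spe:\rH^m(H_{\oK},\cL)\longrightarrow \rH^m(H_k,\cL)
$$
is injective for $m\le s-2$ and bijective for $m\le s-3$.
\end{theorem}

There is no condition on $C_0$ apart from tameness. In degree $0$ we obtain
a Riemann existence theorem in characteristic $p$.

\begin{corollary}\label{existence}
Let $G\subset\mathfrak S_d$, and let $C_1,\dots,C_n$ be nontrivial, with
indices $a_1,\dots,a_n$.
\begin{enumerate}
\item If any two of the $a_i$ have sum less than $p$, then every component
of $H_{\oK}$ contains a cover with good reduction. In particular, if a
tuple \eqref{nielsen} exists, then a cover of type $C$ exists over $k$ for
general branch points.
\item If $n\ge3$ and any three of the $a_i$ have sum less than $p$, then
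the irreducible components of $H_k$ are in bijection with the pure braid
orbits of tuples \eqref{nielsen}.
\end{enumerate}
\end{corollary}

The bound in (1) is sharp, and (2) fails if sums equal to $p+1$ are allowed
(see \ref{Sec:sharp}). As an instance of (2), Fried's classification
\cite{Fried} of the components of spaces of $3$-cycle covers holds in every
characteristic $p\ge7$.

\begin{corollary}\label{simple}
Let $p\ge5$. For all $d$ and $g$, the Hurwitz space of simply branched
covers of degree $d$ and genus $g$, with ordered branch points, has the
same cohomology with $\ZZ/N\ZZ$-coefficients in characteristics $p$ and $0$
in degrees $m\le p-4$.
\end{corollary}

\begin{corollary}\label{linear}
Let $p$ be odd and prime to $q$, and let $G\subset\GL_r(\FF_q)$. Assume
that the elements of $C_1,\dots,C_n$ are nontrivial and fix subspaces of
codimension at most $a$. Then the conclusion of Theorem~\ref{main} holds
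for every $s$ with $2\le s\le n$ and $sa\le(1-\frac1p)\log_qp$,
independently of $r$.
\end{corollary}

Theorem~\ref{main} also shows that $\operatorname{Gal}(\oK/K)$ acts
trivially on $\rH^m(H_{\oK},\cL)$ for $m\le s-2$. Thus for $s\ge2$ the
components of $H_{\oK}$ are defined over $W(k)[1/p]$.

\subsection{Earlier work}
Fulton \cite{Fulton} proved that the space of simply branched covers of
degree $d$ is irreducible when $p>d$. Abramovich and Oort \cite{AO} took up
the problem of compactifying it when $p\le d$. Irreducibility in all
characteristics was proved by Christ, He and Tyomkin \cite{CHT}, using
tropical geometry and Severi varieties. Theirs is the result closest to
ours. For $p\ge5$ it is the case $m=0$ of Corollary~\ref{simple}, with a
different proof; we do not recover it for $p=2,3$. A comparison of
cohomology for $p\nmid|G|$ is given in \cite[\S7]{EVW}.

For other ramification types with $p$ dividing $|G|$, there are good
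reduction criteria when the Sylow subgroup has order $p$
\cite{Raynaud,BW}, and results on genus $0$ covers with one ramification
point over each branch point \cite{Osserman,BO}. Hippold \cite{Hippold}
constructs logarithmic Hurwitz spaces in degree $p$. Bouw \cite{Bouw} showed
that some covers of the generic pointed line cannot be built inductively by
degeneration. Our method does not require tame degenerations. It is
confined to bases of genus $0$.

The contraction we use is induced by the algebraic form, due to Keel, of
the quotient of $\oM_{g,\nu}$ studied by Kontsevich and Looijenga
\cite{Looijenga}. The count of local moduli in Appendix~\ref{App} follows
ideas of Harbater \cite{Harbater} and Pries \cite{Pries}.

\subsection{Organization}
Section~\ref{Sec:model} constructs the compactification and its
contraction. Section~\ref{Sec:wild} bounds the dimension of the image of
the wild locus. Section~\ref{Sec:spec} deduces Theorem~\ref{main}. The
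corollaries and the examples of sharpness are in
Section~\ref{Sec:examples}. Appendix~\ref{App} contains two lemmas on
fields of definition of wildly ramified covers.

\section{The model $\oH$ and its contraction}\label{Sec:model}

We write $\oM=\oM_{0,n+1}$ and $D=n-2$. Thus $D$ is the relative dimension
of $H$ over $R$.

\subsection{Construction of $\oH$}
The source $Y$ of a cover of type $C$ is marked by the \'etale divisors
$P_0,\dots,P_n$, the reduced preimages of $b_0,\dots,b_n$. Let $g$ be its
genus and $\nu=\sum\deg P_i$. Since $2g-2+\nu=|G|(n-1)>0$, this marked curve
is stable. Let
$$
\cS=\Big[\,\ocM_{g,\nu}\Big/\prod_i\mathfrak S_{\deg P_i}\Big]
$$
be the stack over $R$ of stable curves with such markings, and let $\cN$ be
the stack of objects of $\cS$ with an action of $G$. Automorphism schemes
of stable curves are finite and unramified, so $\cN\to\cS$ is finite.
The coarse space $\mathsf N$ of $\cN$ is therefore projective over $R$.

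Let $\oH$ be the normalization of $\mathsf N\times_R\oM$ in $H$. It is
normal, flat and projective over $R$. By Zariski's main theorem the map
$j:H\to\oH$ is a dense open immersion. The generic fiber $\oH_K$ is the
coarse space of the stack of admissible $G$-covers of type $C$ \cite{ACV}.
In particular it is finite over $\oM_K$, and the preimage of $M_K$ is $H_K$.

\subsection{Limits of covers}\label{limits}
A geometric point $z$ of $\oH_k$ determines a stable marked curve $Y_z$
with an action of $G$. After enlarging its field $k'$, we can find a
complete discrete valuation ring $A$ of characteristic $0$ with residue
field $k'$, and a map $\Spec A\to\oH$ sending the closed point to $z$ and
the generic point into $H$. After a finite extension of $A$, the generic
point is a cover whose source has a stable marked model $\cY$, with all
markings split into sections. The group $G$ acts on $\cY$, and the special
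fiber is $Y_z$. We use two standard facts.
\begin{enumerate}
\item The quotient $\cX=\cY/G$ is a semistable curve, and smooth points of
$\cY$ map to smooth points of $\cX$ \cite[Proposition 10.3.48]{Liu}. So the
$b_i$ extend to disjoint sections of the smooth locus of $\cX$.
\item The subgroup acting trivially on a component of $Y_z$ is a $p$-group,
because $Y_z$ is reduced. If it is trivial, then $\cY\to\cX$ is \'etale at
the generic point of that component.
\end{enumerate}

\begin{definition}
The point $z$ is \emph{wild} if some element of order $p$ has a fixed point
on $Y_z$. The wild points form a closed subset $W\subset\oH_k$, disjoint
from $H$.

Choose a point $P\in P_0$ on $Y_z$. The \emph{principal component} of $z$
is the normalization $Z$ of the component of $Y_z$ through $P$. It is a
smooth stable pointed curve when marked by its \emph{special points}, that
is, the markings and the branches of nodes. Let $\tau(z)$ be the
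transcendence degree over $k$ of the field of moduli of this pointed curve.
As $G$ is transitive on $P_0$, the choice of $P$ does not matter.
\end{definition}

\subsection{The line bundle $\Psi$}
Let $\psi_1,\dots,\psi_\nu$ be the cotangent line bundles on $\ocM_{g,\nu}$.
The tensor product of those belonging to the points of $P_0$ descends to
$\cS$, and a positive power descends to the coarse space of $\cS$. Let
$\Psi$ be its pullback to $\oH$. We need the following results.
\begin{itemize}
\item (Keel \cite[Theorem 0.4]{Keel}.) Over any field, each $\psi_i$ is nef
and has positive degree on every complete curve meeting the interior of
$\ocM_{g,\nu}$. In positive characteristic it is semiample. (Keel states
this for the log dualizing sheaf of the universal curve over
$\ocM_{g,\nu-1}$, which is $\psi_\nu$.)
\item (Kapranov \cite{Kapranov}.) In genus $0$, each $\psi_i$ is globally
generated.
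\item (Witaszek \cite[Theorem 1.2]{Witaszek}.) A line bundle on a proper
$R$-scheme is semiample if its restrictions to the generic and special
fibers are semiample.
\end{itemize}

\begin{proposition}\label{contraction}
The line bundle $\Psi$ is semiample. Let $\pi:\oH\to U$ be the morphism
defined by a globally generated power, where $U$ is its image. Then:
\begin{enumerate}
\item the restriction of $\pi$ to $H$ is quasi-finite;
\item if $T\subset\oH_k$ is an irreducible closed subset with geometric
generic point $z$, then $\dim\pi(T)\le\tau(z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Keel's theorem, and by taking products of translates of sections, our
line bundle is semiample on the coarse space of $\cS_k$. This space maps to
the special fiber of the coarse space of $\cS$ by a finite universal
homeomorphism, which does not affect semiampleness \cite[Lemma 1.4]{Keel}.
So $\Psi$ is semiample on $\oH_k$. For an admissible cover, the cotangent
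line at $b_0$ is a fixed positive power of the cotangent line at any point
of $P_0$. Hence on $\oH_K$ a power of $\Psi$ is the pullback of a power of
the cotangent line bundle of $\oM$ at $b_0$, and so is semiample.
Witaszek's theorem gives the first assertion.

(1) Consider a complete curve in a fiber of $\oH\to\Spec R$ which meets
$H$. A stable marked curve has only finitely many $G$-actions, so the image
of this curve in the coarse space of $\cS$ is not a point. That image meets
the interior, so $\Psi$ has positive degree on the curve, and $\pi$ does
not contract it.

(2) There is an alteration $T'\to T$ on which the normalized components of
$Y_z$, with their special points ordered, extend to a morphism
$$
T'\longrightarrow\prod_v\ocM_{g_v,\nu_v}.
$$
Its composite with the gluing map induces the given map from $T'$ to the
coarse space of $\cS$. Cotangent lines at markings are compatible with
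gluing. Thus $\Psi|_{T'}$ is a power of a product of line bundles pulled
back from the factors $v$ which carry points of $P_0$. The group $G$
permutes these components transitively, so their classifying maps agree up
to reordering of the special points. A power of $\Psi|_{T'}$ is therefore
pulled back from the image of $T'$ in the coarse space of a single factor,
that of $Z$. This image has dimension $\tau(z)$. So $\Psi^{\tau(z)+1}$ is
numerically trivial on $T'$, which proves (2).
\end{proof}

\section{The wild locus}\label{Sec:wild}

The goal of this section is the following estimate.

\begin{proposition}\label{codim}
Under the hypotheses of Theorem~\ref{main} we have
$$
\dim\pi(W)\le D-(s-1).
$$
\end{proposition}

If $p\nmid|G|$ then $W$ is empty, so assume $p$ divides $|G|$. Let $z$ be a
geometric generic point of a component of $W$. We keep the notation $A$,
$k'$, $\cY$, $\cX$, $P$, $Z$ of Section~\ref{Sec:model}. By
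Proposition~\ref{contraction} it is enough to bound $\tau(z)$.

\medskip
{\sc The cover seen from $P$.}
The sections of $P_0$ are disjoint, so the stabilizer of $P$ is that of the
section through it. This group has order prime to $p$. It contains the
subgroup acting trivially on $Z$, which is a $p$-group and hence trivial.
So the stabilizer $G_Z$ of $Z$ acts faithfully, and we get a
\emph{separable} cover
$$
Z\longrightarrow Z/G_Z\simeq\PP^1_{k'}.
$$

Contracting all other components of the special fiber of $\cX$ gives a
smooth model $\PP^1_A$. We choose its coordinate so that $b_0=\infty$. The
section $b_0$ meets none of the contracted components. Therefore
$b_1,\dots,b_n$ specialize to points $x_1,\dots,x_r$ of the affine line,
which we take to be distinct. Let $S_l\subset\{1,\dots,n\}$ be the set of
$i$ such that $b_i$ specializes to $x_l$. For $S\subset\{1,\dots,n\}$ write
$a_S=\sum_{i\in S}a_i$.

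Let $\cY'$ be the normalization of $\PP^1_A$ in the generic fiber of $\cY$.
There is a $G$-equivariant birational morphism $\cY\to\cY'$. The map
$\cY'\to\PP^1_A$ is \'etale over the generic point of the special fiber. By
purity of the branch locus, it is \'etale away from the sections $b_i$. In
particular $\cY'$ is smooth and unmarked above every point of the special
fiber other than $\infty,x_1,\dots,x_r$. By stability, $\cY\to\cY'$ is an
isomorphism there. We conclude that
\begin{itemize}
\item all special points and all ramification points of $Z$ lie over
$\infty,x_1,\dots,x_r$;
\item the cover $Z\to\PP^1$ is tame over $\infty$.
\end{itemize}

\medskip
{\sc Conductors.}
For each $l$, choose a point of $Z$ over $x_l$. Let $I_l$ be its inertia
group, with upper ramification filtration $I_l^u$, and put
$I_l^{u+}=\bigcup_{u'>u}I_l^{u'}$. Let $\Gamma_l\supset I_l$ be the
stabilizer of the image of this point in $\cY'$. The Swan conductor of $V$
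at $x_l$ is
$$
\Sw_l=\int_0^\infty a(I_l^u)\,du .
$$

\begin{lemma}\label{conductor}
We have $a(\Gamma_l)+\Sw_l\le a_{S_l}$.
\end{lemma}

\begin{proof}
We drop the index $l$. The representation $V$ is defined over a finitely
generated ring in which $p$ is invertible. Reducing modulo a suitable
maximal ideal preserves the finitely many numbers $a(\Gamma)$. So we may
assume that the coefficient field is finite.

Let $\cF$ be the lisse sheaf with monodromy $V$ on the complement of the
sections $b_i$ in $\PP^1_A$, and let $\iota$ be the inclusion of this
complement. Let $\cD$ be the geometric Milnor fiber of $\PP^1_A$ at $x$.
The theorem of Deligne and Laumon \cite[Th\'eor\`eme 5.1.1]{Laumon} states
that $\dim\rH^1(\cD,\iota_!\cF)$ is the sum of the total dimensions (rank
plus Swan conductor) of $\cF$ at the punctures of $\cD$, minus the total
dimension at $x$ on the special fiber. The punctures are in characteristic
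$0$, so
$$
\dim\rH^1(\cD,\iota_!\cF)=(|S|-1)\dim V-\Sw .
$$

The surface $\cY'$ is normal and its special fiber is generically reduced,
hence reduced. So it stays normal after any finite extension of $A$, and
its geometric Milnor fibers are integral. It follows that the monodromy
group of the cover over $\cD$ is $\Gamma$, and
$\rH^0(\cD,\iota_*\cF)=V^\Gamma$. On $\cD$, the cokernel of
$\iota_!\cF\to\iota_*\cF$ is supported at the points $b_i$, $i\in S$, with
stalks of dimension $\dim V-a_i$. The long exact sequence gives
$$
\dim\rH^1(\cD,\iota_!\cF)\ \ge\ |S|\dim V-a_S-\dim V^\Gamma .
$$
Comparing the two displays proves the lemma.
\end{proof}

Define the nonnegative integers
$$
w_l=\sum_{i\ge0}\log_p|I_l^{i+}|,
$$
where the sum is over integers $i$.

\begin{lemma}\label{wbound}
\begin{enumerate}
\item For every $l$ we have $\beta w_l<a_{S_l}$.
\item For some $l$ we have $a_{S_l}\ge\beta$.
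\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear if $w_l=0$. Otherwise let $u_0>0$ be the last jump of
$I_l$. The groups $I_l^{i+}$ are $p$-groups, so
$\beta w_l\le\sum_{i\ge0}a(I_l^{i+})$. We have
$a(I_l^{0+})\le a(\Gamma_l)$, and
$$
a(I_l^{i+})\le\int_{i-1}^i a(I_l^u)\,du\qquad(i\ge1).
$$
For $i=\lceil u_0\rceil$ the left side is $0$, while the right side is
positive because $\beta>0$. Hence $\beta w_l<a(\Gamma_l)+\Sw_l$, and
Lemma~\ref{conductor} applies.

(2) As $z$ is wild, an element of order $p$ fixes a point of $Y_z$, and
hence fixes its image in $\cY'$. This image must lie over some $x_l$. So
$\Gamma_l$ contains a subgroup $Q$ of order $p$, and
$a_{S_l}\ge a(\Gamma_l)\ge a(Q)\ge\beta$.
\end{proof}

{\sc Moduli of the principal component.}

\begin{lemma}\label{moduli}
We have $\tau(z)\le r-2+\sum_l w_l$.
\end{lemma}

\begin{proof}
Let $k_0\subset k'$ be the algebraic closure of the field of moduli of the
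pointed curve $Z$. This curve descends to $k_0$. So does the action of
$G_Z$, since the automorphisms of $Z$ preserving the set of special points
form a finite unramified group scheme. Choose a coordinate $\xi_0$ on
$Z/G_Z$, defined over $k_0$, with its pole at the image of $P$. Enlarging
$k'$ if needed, choose $\lambda,\mu\in k'$ algebraically independent over
$k_0$. We use the coordinate $\xi=\lambda\xi_0+\mu$ to identify $Z/G_Z$
with $\PP^1$.

By Lemma~\ref{local}, the local extension at $x_l$, in the parameter
$\xi-x_l$, is defined over an algebraically closed field of transcendence
degree at most $w_l$ over $k$. The local extension at $\infty$ is tame, so
it is defined over $k$. By Lemma~\ref{global}, the cover $\xi:Z\to\PP^1$
descends to an algebraically closed field $k_1\subset k'$ which contains
$x_1,\dots,x_r$ and satisfies
$$
\operatorname{trdeg}_k k_1\le r+\sum_l w_l .
$$
The special points lie over $\infty,x_1,\dots,x_r$, so they are rational on
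this model. Thus $k_0\subset k_1$.

We now have two models of the pointed curve $Z$ over $k_1$. Their scheme of
isomorphisms is finite, so the given isomorphism over $k'$ is defined over
$k_1$. Therefore $\xi$ and $\xi_0$ are functions on the same curve over
$k_1$, and $\lambda,\mu\in k_1$. This gives
$\tau(z)+2\le\operatorname{trdeg}_kk_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{codim}]
Since $\sum_l|S_l|=n$, Lemma~\ref{moduli} reads
$$
D-\tau(z)\ \ge\ \sum_l\big(|S_l|-1-w_l\big).
$$
If $|S|<s$ then $a_S<\beta$, since $S$ can be enlarged to a set with $s$
elements and the $a_i$ are positive. If $|S|\ge s$ then
$a_S\le\beta|S|/s$, by averaging over the subsets of $S$ with $s$ elements.
In both cases Lemma~\ref{wbound}(1) gives
$w_l\le\lceil|S_l|/s\rceil-1$, that is,
$$
|S_l|-1-w_l\ \ge\ |S_l|-\lceil|S_l|/s\rceil .
$$
The function $t\mapsto t-\lceil t/s\rceil$ on positive integers is
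nonnegative and nondecreasing, and it equals $s-1$ at $t=s$. By
Lemma~\ref{wbound}(2), some $S_l$ has at least $s$ elements. Hence
$D-\tau(z)\ge s-1$.
\end{proof}

\section{Specialization}\label{Sec:spec}

We now prove Theorem~\ref{main}. We write $R\psi$ and $R\phi$ for nearby
and vanishing cycles over $R$.

\medskip
{\sc Away from the wild locus.}
Let $\gamma:\oH\setminus W\to\oM$ be the projection.

\begin{lemma}\label{tame}
The morphism $\gamma$ is quasi-finite, and $\gamma^{-1}(M)=H$.
\end{lemma}

\begin{proof}
We know this over $K$. Let $z$ be a geometric point of $\oH_k\setminus W$,
and choose $\cY\to\cX$ as in \ref{limits}. No nontrivial element acts
trivially on a component of $Y_z$. By purity, $\cY\to\cX$ is \'etale over
the smooth locus of $\cX$ away from the sections $b_i$. So the nodes of
$Y_z$ are exactly the points above the nodes of the special fiber $X_z$ of
$\cX$. Each normalized component of $Y_z$ is a tame Galois cover of its
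image, branched only at special points.

A component of $X_z$ with at most two special points would be covered by
rational curves with at most two special points, contrary to the stability
of $Y_z$. So $X_z$ is stable and represents $\gamma(z)$. Given $X_z$, there
are finitely many tame $G$-covers of its components branched at the special
points, and finitely many ways to glue them over the nodes. Since
$\oH\to\mathsf N\times_R\oM$ is finite, $\gamma$ is quasi-finite.

If $X_z$ is smooth, then $\cY\to\cX$ is a cover of type $C$ over $A$. It
defines a map $\Spec A\to H$, which agrees with the given map to $\oH$ by
separatedness. So $z$ lies in $H$.
\end{proof}

\begin{lemma}\label{acyclic}
For any $\cL$ as in the theorem, the complex $R\phi(j_!\cL)$ on $\oH_k$ is
supported on $W$.
\end{lemma}

\begin{proof}
Let $z$ be a closed point of $\oH_k\setminus W$. By Lemma~\ref{tame}, the
map of strict localizations $\oH_{(z)}\to\oM_{(\gamma(z))}$ is finite, and
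it is \'etale over $M$. The direct image of $j_!\cL$ is therefore the
extension by zero of a lisse sheaf on the preimage of $M$. The boundary of
$\oM$ is a relative normal crossings divisor, and its generic points have
characteristic $0$. So this lisse sheaf is tamely ramified along it. The
extension by zero of such a sheaf has no vanishing cycles
\cite[Exp.~XIII, 2.1.11]{SGA7}. Since vanishing cycles commute with finite
direct images, $R\phi(j_!\cL)_z=0$.
\end{proof}

{\sc Vanishing cycles on $U$.}
Let $\cL^\vee$ be the dual of $\cL$. By Proposition~\ref{contraction}(1),
$$
\cG=R\pi_*j_!\cL^\vee=R(\pi|_H)_!\cL^\vee
$$
is a constructible sheaf on $U$, placed in degree $0$. As $\pi$ is proper,
$R\phi\cG=R\pi_*R\phi(j_!\cL^\vee)$. By Lemma~\ref{acyclic} and
Proposition~\ref{codim},
$$
\dim\operatorname{Supp}R^b\phi\cG\le D-s+1\qquad\text{for all }b.
$$

Both fibers of $U$ have dimension at most $D$. Nearby cycles are right
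exact for the perverse $t$-structure \cite[4.4.2]{BBD}, so
$\dim\operatorname{Supp}R^b\psi\cG\le D-b$. For $b\ge1$ we have
$R^b\phi\cG=R^b\psi\cG$. Therefore
$$
\dim\operatorname{Supp}R^b\phi\cG\le D-b\qquad\text{for all }b,
$$
the case $b\le0$ being trivial.

The cohomology of a constructible sheaf vanishes above twice the dimension
of its support. Adding the two bounds, we get $\rH^t(U_k,R^b\phi\cG)=0$ for
$t+b>2D-s+1$. Consequently
$$
\rH^i(U_k,R\phi\cG)=0\qquad\text{for }i\ge2D-s+2 .
$$

\medskip
{\sc Duality.}
Since $U$ is proper over $R$, there is an exact sequence
$$
\rH^{i-1}(U_k,R\phi\cG)\to\rH^i_c(H_k,\cL^\vee)
\xrightarrow{\ \spe_c\ }\rH^i_c(H_{\oK},\cL^\vee)\to\rH^i(U_k,R\phi\cG).
$$
So $\spe_c$ is surjective for $i\ge2D-s+2$ and bijective for $i\ge2D-s+3$.

The scheme $H$ is smooth of relative dimension $D$. Cup products and its
trace map commute with base change from $\oR$ to $k$ and to $\oK$. Hence
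$\spe_c$ in degree $2D-m$ is the transpose of $\spe$ in degree $m$ under
Poincar\'e duality. It follows that $\spe$ is injective for $m\le s-2$ and
bijective for $m\le s-3$. This proves Theorem~\ref{main}. \qed

\section{Examples}\label{Sec:examples}

\subsection{Permutation groups and linear groups}\label{Sec:beta}
Let $G\subset\mathfrak S_d$ and $V=\QQ^d$. If a $p$-subgroup $Q$ has orbits
of sizes $d_1,\dots,d_t$, then
$$
\log_p|Q|\le\sum_iv_p(d_i!)\le\sum_i\frac{d_i-1}{p-1}=\frac{a(Q)}{p-1}.
$$
So $\beta\ge p-1$.

To prove Corollary~\ref{existence}, enlarge $K$ so that the connected
components of $H$ have geometrically connected generic fibers. For constant
coefficients, $\spe$ in degree $0$ is restriction of locally constant
functions from $H$ to $H_k$. It is injective exactly when every component
has nonempty special fiber. It is bijective exactly when these fibers are
also connected. We apply Theorem~\ref{main} with $s=2$ and $s=3$. It remains
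to note that $H_k$ is \'etale over $M_k$, so its connected components are
irreducible and dominate $M_k$.

For Corollary~\ref{simple}, take all the $C_i$ to be the class of
transpositions in $\mathfrak S_d$, so that $n=2g+2d-3$. If $p\le d$ then
$n\ge p-1$, and we take $s=p-1$. If $p>d$ then $W$ is empty, and
Section~\ref{Sec:spec} gives an isomorphism in every degree.

For Corollary~\ref{linear}, let $V=\FF_q^r$. Let $f$ be the order of $q$
modulo $p$, and let $v=v_p(q^f-1)$. A $p$-subgroup $Q$ acts faithfully on
$V/V^Q$, which has dimension $c=a(Q)$. Hence
$$
\log_p|Q|\le v_p\big(|\GL_c(\FF_q)|\big)=\sum_{1\le i\le c/f}\big(v+v_p(i)\big)
\le\frac cf\Big(v+\frac1{p-1}\Big)\le\frac cf\cdot\frac{pv}{p-1}.
$$
Since $p^v<q^f$, we get $\beta\ge(1-\frac1p)\log_qp$.

\subsection{Sharpness}\label{Sec:sharp}
Let $p\ge5$. In both examples $G$ is the monodromy group of a polynomial.
The class $C_0$ consists of full cycles, and $C_i$ consists of cycles of
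length $a_i+1$ for $i\ge1$.

First let $a_1+a_2=p$ with $a_1,a_2\ge2$. In characteristic $0$, take a
polynomial of degree $p+1$ with derivative $y^{a_1}(y-1)^{a_2}$. All its
ramification indices are prime to $p$. A cover of the same type over $k$
would give a polynomial with this derivative, up to a scalar. But the
coefficient of $y^{p-1}$ is $-a_2\ne0$ in $k$, so there is no such
polynomial. Thus $H_k$ is empty, and the bound in
Corollary~\ref{existence}(1) cannot be weakened.

Next let $a_1+a_2+a_3=p+1$ with all $a_i\ge2$. Consider polynomials of
degree $p+2$ with distinct critical values and with derivative
$$
y^{a_1}(y-1)^{a_2}(y-\lambda)^{a_3}.
$$
In characteristic $0$ they form an irreducible family, parametrized by an
open subset of the $\lambda$-line. Over $k$ the coefficient of $y^{p-1}$
must vanish, which means
$$
a_3(a_3-1)\lambda^2+2a_2a_3\lambda+a_2(a_2-1)=0 .
$$
This quadratic has discriminant $-4a_1a_2a_3\ne0$, and its values at $0$
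and $1$ are $a_2(a_2-1)$ and $a_1(a_1-1)$. So it has two distinct roots,
both different from $0$ and $1$. Each root occurs: adding a general
multiple of $y^p$ to a primitive makes the critical values distinct.

These tame covers lift to characteristic $0$ together with their Galois
closures. Hence a component of $H_{\oK}$ lying over the irreducible family
has reductions with both values of $\lambda$, and its special fiber is
disconnected. Here any two of the $a_i$ have sum less than $p$. So in
Theorem~\ref{main} the map $\spe$ need not be surjective for $m=s-2$.

\subsection{Isogenies of elliptic curves}
Let $p$ be odd, let $G\subset\mathfrak S_p$ be dihedral of order $2p$, and
let $C$ consist of four copies of the class of reflections. A cover of type
$C$ is an \'etale $p$-isogeny onto a double cover of the line branched at
four points. Here $D=1$ and $a_i=(p-1)/2$, so $s=2$ is allowed. Besides the
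closure of $H_k$, the curve $\oH_k$ has components along which the isogeny
becomes a $\mu_p$-torsor, as in \cite[\S4.2]{AR}. They lie in $W$, and by
Proposition~\ref{codim} the map $\pi$ contracts them to points.

\appendix

\section{Fields of definition of wild covers}\label{App}

All fields denoted $k'$, $k_1$, $k_2$ below are algebraically closed
extensions of $k$. Write $\Pi_{k'}$ for the absolute Galois group of
$k'((t))$. Let $k_1\subset k'$. A finite separable extension of $k_1((t))$
is totally ramified, so it remains a field, with the same ramification
filtration, after extension of scalars to $k'((t))$. Thus
$\Pi_{k'}\to\Pi_{k_1}$ is surjective and respects the upper filtrations.

\begin{lemma}\label{local}
Let $\rho:\Pi_{k'}\to I$ be a continuous surjection onto a finite group,
and let $w=\sum_{i\ge0}\log_p|I^{i+}|$. Then $\rho$ factors through
$\Pi_{k_1}$ for some $k_1\subset k'$ of transcendence degree at most $w$
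over $k$.
\end{lemma}

\begin{proof}
We use induction on $|I|$. If $\rho$ is tame, take $k_1=k$. Otherwise let
$u>0$ be the last jump and put $E=I^u$. This is an elementary abelian
$p$-group, normal in $I$ and central in $I^{0+}$. The invariant $w$ of
$I/E$ is $w-\lceil u\rceil\dim_{\FF_p}E$. By induction, $\rho$ modulo $E$
factors through $\Pi_{k_2}$, where $k_2$ has transcendence degree at most
this number.

The group $\Pi_{k_2}$ has $p$-cohomological dimension at most $1$. So the
map $\Pi_{k_2}\to I/E$ lifts to a homomorphism $\rho_0:\Pi_{k_2}\to I$. We
have $\rho=c\,\rho_0$ for a cocycle $c:\Pi_{k'}\to E$.

Put $e=|I/I^{0+}|$ and $\sigma^e=t$. The Galois group of $k'((\sigma))$
acts trivially on $E$, and Artin--Schreier theory gives
$$
\rH^1(\Pi_{k'},E)=\bigoplus_{i>0,\ p\nmid i}
\big(E\otimes_{\FF_p}k'\sigma^{-i}\big)^{\mu_e}.
$$
Write $c_i$ for the components of the class of $c$. The $i$-th summand is
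an eigenspace of $\mu_e$ in $E\otimes k'$. It is defined over $k$ and
depends only on $i$ modulo $e$. The summands with $i\le eu$ therefore have
total dimension at most $\lceil u\rceil\dim_{\FF_p}E$. A class vanishes on
$\Pi_{k'}^{u+}$ if and only if its components with $i>eu$ are zero.

We claim that $c_i$ is defined over $k_2$ for $i>eu$. Let
$\alpha\in\Aut(k'/k_2)$ act on the coefficients of $k'((t))$. Extend it to
the separable closure so that it fixes the separable closure of $k_2((t))$.
The induced automorphism of $\Pi_{k'}$ preserves the upper filtration and
commutes with the projection to $\Pi_{k_2}$. On $\Pi_{k'}^{u+}$ the map
$\rho$ is trivial, so $c=\rho_0^{-1}$ there, and this is invariant under
$\alpha$. Thus ${}^\alpha c-c$ vanishes on $\Pi_{k'}^{u+}$, and
$\alpha(c_i)=c_i$ for $i>eu$. The fixed field of $\Aut(k'/k_2)$ is $k_2$,
which proves the claim.

Let $k_1$ be the algebraic closure of the field generated over $k_2$ by the
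coordinates of the $c_i$ with $i\le eu$. Its transcendence degree over $k$
is at most $w$, and the class of $c$ comes from $\Pi_{k_1}$. Coboundaries
factor through $\Pi_{k_1}$ as well. Hence so do $c$ and $\rho$.
\end{proof}

\begin{lemma}\label{global}
Let $k_1\subset k'$, and let $f:Z\to\PP^1_{k'}$ be a finite separable
morphism from a smooth curve, with branch points in $\PP^1(k_1)$. At each
branch point $x$ choose a parameter $t$ defined over $k_1$. Assume that the
completion of $f_*\cO_Z$ at $x$ is obtained by extension of scalars from a
finite $k_1[[t]]$-algebra $B_x$ which is a product of discrete valuation
rings. Then $f$ descends to $k_1$.
\end{lemma}

\begin{proof}
Each factor of $B_x$ has the form $k_1[[t]][y]/(F)$ with $F$ separable.
Choose $h$ such that $F'(y)$ divides $t^h$ in every factor, for every $x$.
Spread out $f_*\cO_Z$ to a finite locally free algebra $\cA$ on $\PP^1_T$,
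where $T=\Spec O$ and $O\subset k'$ is finitely generated over $k_1$. We
may assume that $\cA$ is \'etale away from the branch points, and that at
each of them we have an isomorphism
$$
(B_x/t^{2h+1})\otimes_{k_1}O\simeq\cA/t^{2h+1}.
$$
Idempotents lift to the completion $\widehat\cA_x$. By Newton's lemma, the
image of $y$ in each factor is congruent modulo $t$ to an exact root of
$F$. This gives a map $B_x\otimes_{k_1[[t]]}O[[t]]\to\widehat\cA_x$. It is
an isomorphism modulo $t$, and hence an isomorphism.

Fix a closed point $o\in T$, and let $T_i$ be its $i$-th infinitesimal
neighborhood. Away from the branch points, \'etaleness shows that the
identity of the fiber $\cA_o$ lifts uniquely to an isomorphism between
$\cA|_{T_i}$ and the constant family $\cA_o\otimes\cO_{T_i}$. By the
previous paragraph it also lifts on the completion at each branch point. By
uniqueness the two lifts agree on the punctured formal disks. So they glue
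to an isomorphism over $\PP^1_{T_i}$.

The isomorphisms between $\cA$ and $\cA_o\otimes\cO_T$ are represented by
an affine $T$-scheme of finite type. It has a point over every $T_i$, so by
Krull's intersection theorem it dominates $T$. It therefore has a
$k'$-point above the inclusion $O\subset k'$. This means that
$f_*\cO_Z\simeq\cA_o\otimes_{k_1}k'$.
\end{proof}

\end{document}
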